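\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\kk}{\mathbf k}
\newcommand{\E}{\mathcal E}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Qg}{Q_{\rm gain}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Sharp H\"older regularity of the Boltzmann equation past an array of obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cutoff Boltzmann equation with specular reflection outside a finite or infinite family of separated, uniformly convex obstacles. For a $C^{0,\theta}$ datum, $0<\theta\le1$, a solution with Gaussian tails has H\"older exponent $\theta2^{-k}$ at points whose backward trajectory grazes $k$ times, for as long as the tails persist. For one obstacle this gives $C^{0,\frac12}_{x,v}$ up to the boundary, with no singular weight and no restriction to short times. For several obstacles without eclipse it gives $C^{0,\frac14}_{x,v}$. These exponents are sharp for the nonlinear equation. Outside four balls no positive exponent works for all smooth data, and outside a suitable non-convex $C^\infty$ obstacle a smooth datum produces a discontinuous solution.
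\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The density $F(t,x,v)\ge0$ of a dilute gas obeys the Boltzmann equation
\begin{equation}\label{Boltz}
\p_tF+v\cdot\nabla_xF=\Qg(F,F)-\nu(F)F,\qquad F|_{t=0}=F_0,
\end{equation}
where
\[
\Qg(F,F)=\iint_{\R^3\times\Sp}B\,F(u')F(v')\,d\omega du,\qquad
\nu(F)=\iint_{\R^3\times\Sp}B\,F(u)\,d\omega du,
\]
and $v'=v-((v-u)\cdot\omega)\omega$, $u'=u+v-v'$. We consider the cutoff kernels
\begin{equation}\label{kernel}
B=|v-u|^\gamma q\Big(\frac{v-u}{|v-u|}\cdot\omega\Big),\qquad -1<\gamma\le1,\qquad 0\le q(s)\le C|s|,
\end{equation}
which include hard spheres.

In the presence of a wall, the regularity of $F$ depends on the shape of the wall. In strictly convex domains, Guo \cite{Guo} proved continuity away from the grazing set, and Guo, Kim, Tonon and Trescases \cite{GKTT1} proved weighted $C^1$ estimates. In non-convex domains, the in-flow, diffuse and bounce-back conditions create discontinuities \cite{Kim}. A BV theory for the first two is developed in \cite{GKTT2}.

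Specular reflection behaves better. For hard spheres outside one uniformly convex obstacle, Kim and Lee \cite{KL} showed that $C^{0,\theta}$ data with $\theta<1$ give $C^{0,\theta/2}$ solutions for a short time. An and Lee \cite{AL} reached the endpoint $\theta=1$ in the same setting. Their estimate is also local in time, and it carries a weight $|v|^{-\delta}$ near the wall, so it does not give $C^{0,\frac12}$ at boundary points with $v=0$. They support the optimality of $\frac12$ by the square-root singularity of the trajectories. They also note that regularity can be worse when the wall has both convex and concave parts \cite[\S1.1]{AL}.

It is natural to ask whether specular reflection gives H\"older continuous solutions outside every smooth obstacle, and with which exponent. We find the exponent for arrays of convex obstacles and show that the general answer is negative.

\begin{theorem}[Informal statement]
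Outside separated, uniformly convex obstacles, a solution with Lipschitz datum and Gaussian tails is $C^{0,2^{-k}}_{x,v}$ at a point whose backward trajectory grazes $k$ times. For each $k$ this exponent is attained. Outside a general $C^\infty$ obstacle, a solution with smooth datum can be discontinuous.
\end{theorem}

In \cite{KL,AL} a trajectory bounces at most once. Here the number of bounces is unbounded, and each one multiplies the derivative of the flow by a factor that blows up at grazing. The collision operator sees all velocities, so every such product enters the estimate at every point. The main task is to show that their velocity averages are integrable along trajectories.

\begin{definition}\label{domain}
Let $\Om=\R^3\setminus\bigcup_iK_i$, where the $K_i$ are finitely or countably many compact convex bodies with $C^2$ boundaries. We assume that all principal curvatures lie in $[1/R_0,1/R_1]$ for some $0<R_1\le R_0<\infty$, and that $\dist(K_i,K_j)\ge d_0>0$ for $i\ne j$. We write $n(y)$ for the unit normal at $y\in\p\Om$ pointing into $\Om$, and $d(x)=\dist(x,\p\Om)$.
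\end{definition}

Periodic arrays are allowed. The boundary condition is
\begin{equation}\label{spec}
F(t,y,v)=F(t,y,R_yv),\qquad R_y=I-2n(y)\otimes n(y),\quad y\in\p\Om .
\end{equation}

\section{Main Theorem and Scheme of Proof}

Write $z=(x,v)$ and $\bar z=(\bar x,\bar v)$. Let $\Phi_\tau$ be the billiard flow on $\overline\Om\times\R^3$, with $(y,v)$ and $(y,R_yv)$ identified for $y\in\p\Om$. At a tangency the particle goes straight on. Successive contacts are with different obstacles, so the flow is defined everywhere. We prove statements about $\Phi_\tau$ for $\tau\ge0$. They hold for $\Phi_{-\tau}$ by the symmetry $v\mapsto-v$.

The collision operator commutes with $R_y$. A \emph{solution} on $[0,T]$ is a Borel function $F\ge0$ with a Gaussian upper bound that satisfies \eqref{spec} and, at every point,
\begin{equation}\label{Duh}
F(t,z)=F_0(\Phi_{-t}z)+\int_0^t\big[\Qg(F,F)-\nu(F)F\big](s,\Phi_{s-t}z)\,ds .
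\end{equation}
By conservation of energy in collisions, $0\le F\le Me^{-a|v|^2}$ implies
\begin{equation}\label{Qbd}
\Qg(F,F)\le CM^2\br ve^{-a|v|^2},\qquad \nu(F)\le CM\br v,\qquad \br v:=\sqrt{1+|v|^2}.
\end{equation}

\begin{lemma}[Local existence]\label{exist}
Let $F_0$ be Borel, satisfy \eqref{spec}, and obey $0\le F_0\le M_0e^{-2a|v|^2}$. If $M_0T$ is small enough, depending on $a$ and $B$, there is a solution on $[0,T]$ with $F\le2M_0e^{-a|v|^2}$ and $|F(t)-F_0\circ\Phi_{-t}|\le CM_0^2T$.
\end{lemma}
\begin{proof}
This is the usual contraction argument. Write \eqref{Duh} with the integrating factor $e^{-\int\nu(F)}$ and use the norm $\sup e^{a(2-t/T)|v|^2}|F|$. By \eqref{Qbd} and the bounds
\[
t\br ve^{-at|v|^2/T}\le CT,\qquad \int_0^T\br v^m\tau^{m-1}e^{-a\tau|v|^2/T}d\tau\le CT^m\quad(m=1,2),
\]
the right side is a contraction on the nonnegative functions of norm at most $2M_0$. The last assertion follows from \eqref{Duh} and \eqref{Qbd}.
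\end{proof}

\begin{definition}[Grazing number]\label{grazing}
Fix $0<\e\le\min\{1,d_0/3\}$ and let $(X(\tau),V(\tau))=\Phi_{-\tau}z$. An \emph{encounter} is a connected component of $\{\tau\in[0,t]:d(X(\tau))\le\e\}$. It is \emph{grazing} if $|V\cdot\nabla d(X)|\le\e\br v$ at one of its times. We denote the number of grazing encounters by $k_\e(t,z)$.
\end{definition}

Successive encounters are with different obstacles, so there are at most $1+3|v|t/d_0$ of them. If $v\ne0$ and $\e$ is small, depending on $(t,z)$, then $k_\e(t,z)$ is the number of tangencies of the trajectory.

\begin{theorem}[Main theorem]\label{main}
Let $\Om$ be as in Definition \ref{domain} and $B$ as in \eqref{kernel}. Let $0<\theta\le1$ and $a,M,T>0$. Suppose that $F$ is a solution on $[0,T]$ with
\begin{equation}\label{hyp}
F\le Me^{-a|v|^2},\qquad |F_0(z)-F_0(\bar z)|\le Me^{-a|v|^2}|z-\bar z|^\theta\quad\text{for }|z-\bar z|\le1 .
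\end{equation}
Then for every $0<a'<a$ and every $\e$ as in Definition \ref{grazing} there is $C$ such that
\begin{equation}\label{mainest}
|F(t,z)-F(t,\bar z)|\le Ce^{-a'|v|^2}|z-\bar z|^{\theta2^{-k}},\qquad k=k_\e(t,z),
\end{equation}
for all $t\in[0,T]$ and all $z,\bar z\in\overline\Om\times\R^3$ with $|z-\bar z|\le1$. The constant depends only on $R_0,R_1,d_0,B,\theta,a,a',\e,M,T$.
\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions the following hold.
\begin{enumerate}
\item[(i)] For one obstacle, \eqref{mainest} holds with exponent $\theta/2$ at all points.
\item[(ii)] Suppose that there are finitely many obstacles and that $K_i$ is disjoint from the convex hull of $K_j\cup K_l$ whenever $i\notin\{j,l\}$. Then \eqref{mainest} holds with exponent $\theta/4$ at all points, with $C$ depending also on $\Om$.
\item[(iii)] In general, \eqref{mainest} holds with exponent $\theta2^{-1-3|v|t/d_0}$. Moreover $F(t)$ is $C^{0,\theta}$ near each point with $v\ne0$ whose backward trajectory has no tangency in $[0,t]$.
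\end{enumerate}
\end{corollary}

The assumption in (ii) is Ikawa's no-eclipse condition \cite{Ik}. It always holds for two obstacles.

\begin{theorem}[Sharpness]\label{sharp}
Fix $t>0$.
\begin{enumerate}
\item[(i)] Suppose that a segment in $\overline\Om$, with endpoints in $\Om$, touches $\p\Om$ at exactly $k\ge1$ successive points $y_1,\dots,y_k$, and that $n(y_{j+1})=-n(y_j)$. For each $\theta\in(0,1]$ there are a datum $F_0\in C_c^{0,\theta}(\Om\times\R^3)$, smooth if $\theta=1$, a solution on $[0,t]$, and points $z_\delta\to z\in\Om\times\R^3$, $z_\delta\ne z$, with
\[
|F(t,z_\delta)-F(t,z)|\ge c|z_\delta-z|^{\theta2^{-k}} .
\]
In particular, $\theta/2$ is optimal for every single obstacle, and $\theta/4$ is optimal for every no-eclipse family of at least two obstacles.
\item[(ii)] Let $\Om$ be the exterior of the unit balls centered at $(\pm6,0,0)$, $(-2,0,1)$ and $(2,0,-1)$. For every $\beta>0$ there is a solution with $F_0\in C_c^\infty(\Om\times\R^3)$ and $F(t)\notin C^{0,\beta}_{\rm loc}(\Om\times\R^3)$.
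\end{enumerate}
\end{theorem}

Outside a general bounded smooth obstacle, the billiard flow is defined almost everywhere and preserves Lebesgue measure \cite[Ch.~6]{CFS}. Then \eqref{Duh} and Lemma \ref{exist} hold for each $t$ and almost every $z$.

\begin{theorem}[Discontinuity]\label{disc}
There is a bounded $C^\infty$ obstacle, with exterior $\Om$, such that for every $t>0$ some solution with $F_0\in C_c^\infty(\Om\times\R^3)$ has the following property. There is a point of $\Om\times\R^3$ at which no representative of $F(t)$ is continuous.
\end{theorem}

\begin{remark}
The solutions $F=e^{-|v|^2/4}f$ of \cite{KL,AL} satisfy \eqref{hyp} with $a=\frac14$. Corollary \ref{cor}(i) therefore removes the singular weight of \cite{AL}, and the short-time restriction of both papers. Their weight $e^{\varpi\br v^2t}$ for $f$ is replaced by $e^{\delta|v|^2}$ with $\delta>0$ arbitrary. We do not treat $\gamma\le-1$ or walls with vanishing curvature. The obstacle in Theorem \ref{disc} has a tangency of infinite order, so local H\"older continuity in general real-analytic domains is not decided here.
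\end{remark}

\subsection{A roadmap to the main theorem}

\emph{Step 1} (Reduction to the collision terms). As in the nonlocal-to-local iteration of \cite{KL}, we first estimate the collision terms and then return to $F$. We show that they keep the full exponent $\theta$ in a metric that has a weight $W\approx d^{-1/2}|\log d|^{-2}$ near the wall.

\emph{Step 2} (Averaging). The derivative of the flow is bounded by the product $\Pi$ of the reciprocal cosines of the angles of incidence. By Sinai's mirror equation \cite{Si,CM}, $\Pi$ is controlled by the area expansion of a wave front. For a given sequence of obstacles, the front is a level set of a convex function. This is the classical minimizing property of trajectories between convex walls, cf.\ \cite{Ik,BFK}. An integration by parts then shows that $\Pi$ cannot concentrate, and that its average over directions is at most a multiple of $W$. Averages of products of grazing factors also occur in a recent study of a planar mean-field Lorentz gas \cite{Ca}.

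\emph{Step 3} (Time integration). Along a tangent ray $d$ vanishes quadratically, so $d^{-1/2}$ is not integrable but $W$ is. This closes the iteration. The idea of integrating a boundary singularity along the characteristic comes from \cite{GKTT1,AL}.

\emph{Step 4} (Trajectories). Each grazing encounter costs one square root and the other encounters cost none. This gives \eqref{mainest}.

Below, $C$ and $c$ are positive constants that may depend on $R_0,R_1,d_0,B,\theta,T$ and the Gaussian exponents. Dependence on $M$ enters only in Proposition \ref{semi}, and on $\e$ only in Section \ref{sec:reg}.

\section{Preliminaries}

From now on $F$ satisfies \eqref{hyp}. Suppressing $t$ on the right, put
\[
\E(t;z,\bar z)=|\Qg(z)-\Qg(\bar z)|+\min\{F(z),F(\bar z)\}\,|\nu(z)-\nu(\bar z)| .
\]
For any two points, $F\nu-\bar F\bar\nu=\tilde\nu(F-\bar F)+\min\{F,\bar F\}(\nu-\bar\nu)$, where $\tilde\nu\ge0$ is one of $\nu,\bar\nu$. Hence $\Delta(s)=F(s,\Phi_{s-t}z)-F(s,\Phi_{s-t}\bar z)$ satisfies
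\begin{equation}\label{diff}
\big|\Delta(t)-e^{-\int_0^t\tilde\nu}\Delta(0)\big|\le\int_0^t\E(s;\Phi_{s-t}z,\Phi_{s-t}\bar z)\,ds .
\end{equation}
With $\hat\zeta=\zeta/|\zeta|$, define the Grad-type kernel
\[
\kk_c(v,\zeta)=|\zeta|^{-1}e^{-c|\zeta|^2-c(v\cdot\hat\zeta)^2}.
\]

\begin{lemma}[Nonlinear estimate]\label{nonlin}
Let $w(v)=e^{-\alpha|v|^2}$ with $0<a_1\le\alpha\le a_2<a$. Let $O$ be orthogonal with $|O^{-1}\bar v-v|\le1$, and put
\begin{equation}\label{transl}
z_\zeta=(x,v+\zeta),\qquad \bar z_\zeta=(\bar x,\bar v+O\zeta).
\end{equation}
Then, uniformly in $\alpha$,
\[
\frac{\E(t;z,\bar z)}{w(v)+w(\bar v)}\le CM\int_{\R^3}\kk_c(v,\zeta)\frac{|F(t,z_\zeta)-F(t,\bar z_\zeta)|}{w(v+\zeta)+w(\bar v+O\zeta)}\,d\zeta .
\]
\end{lemma}
\begin{proof}
Let $G(\zeta)=F(t,z_\zeta)$ and $\bar G(\zeta)=F(t,\bar z_\zeta)$. In Carleman's variables $\zeta=v'-v$, $\xi=u'-v$ we have $du\,d\omega=2|\zeta|^{-1}\delta(\zeta\cdot\xi)d\xi d\zeta$, and $B\le C|\zeta+\xi|^{\gamma-1}|\zeta|$. Thus
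\[
\Qg(z)=\iint\mathcal B(\zeta,\xi)G(\zeta)G(\xi)\delta(\zeta\cdot\xi)\,d\xi d\zeta,\qquad 0\le\mathcal B\le C|\zeta+\xi|^{\gamma-1}.
\]
By orthogonal invariance the same formula gives $\Qg(\bar z)$ with $\bar G$. The majorant of $\mathcal B$ is symmetric, so
\[
|\Qg(z)-\Qg(\bar z)|\le C\int\frac{|G-\bar G|(\zeta)}{|\zeta|}\int_{\xi\perp\zeta}|\xi|^{\gamma-1}(G+\bar G)(\xi)\,d\xi\,d\zeta .
\]
Put $p=v\cdot\hat\zeta$ and $\bar p=O^{-1}\bar v\cdot\hat\zeta$. Since $-1<\gamma\le1$, the inner integral is at most $CM(e^{-ap^2}+e^{-a\bar p^2})$. The second term of $\E$ is at most $CM\int e^{-ap^2}|\zeta|^\gamma|G-\bar G|\,d\zeta$.

Finally $w(v+\zeta)/w(v)=e^{\alpha p^2-\alpha(p+|\zeta|)^2}$, and the same holds with bars. As $|p-\bar p|\le1$ and $a_1\le\alpha\le a_2<a$, either ratio times $e^{-ap^2}+e^{-a\bar p^2}$ is at most $Ce^{-2c(p^2+|\zeta|^2)}$. This proves the lemma.
\end{proof}

\begin{lemma}[Radial integral]\label{radial}
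For $v\ne0$ and $\omega\in\Sp$,
\[
\int_0^\infty\kk_c(v,r\omega-v)\,r\,dr\le C\log\frac4{|\omega-\hat v|}.
\]
\end{lemma}
\begin{proof}
Let $\zeta=r\omega-v$, $s=r-|v|$ and $b=|v||\omega-\hat v|$. If $r\notin[|v|/2,2|v|]$, then $r\le2|\zeta|$ and $|s|\le|\zeta|$, so this range contributes at most $C$. Otherwise $|\zeta|^2\approx s^2+b^2$ and
\[
|v||s|\le\big|r^2-|v|^2\big|\le|\zeta|\,(2|v\cdot\hat\zeta|+|\zeta|).
\]
This range contributes at most
\[
C\int_{|s|\le|v|}\frac{|v|}{\sqrt{s^2+b^2}}\exp\Big(-\frac{c'|v|^2s^2}{s^2+b^2}\Big)ds .
\]
The part $|s|\le b$ is bounded. The rest is at most $C|v|e^{-c'|v|^2/2}\log_+(|v|/b)$.
\end{proof}

\section{Geometric Lemmas}\label{sec:geo}

By Blaschke's rolling theorem \cite[\S3.2]{Sch}, for each obstacle $K$ and $y\in\p K$,
\begin{equation}\label{roll}
\overline B(y-R_1n(y),R_1)\subset K\subset\overline B(y-R_0n(y),R_0).
\end{equation}
We call these the inner and outer balls at $y$. The normal $n$ and $\nabla\dist(\cdot,K)$ are uniformly Lipschitz. At most $C(1+R)^3$ obstacles meet a given ball of radius $R$. If $\ell\ge0$, $|\omega|=1$ and $\chi=\omega\cdot n(y)\ge0$, then \eqref{roll} gives
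\begin{equation}\label{dist}
\sqrt{R_0^2+2R_0\ell\chi+\ell^2}-R_0\le\dist(y+\ell\omega,K)\le\ell\chi+\frac{\ell^2}{2R_1}.
\end{equation}

Define
\[
W(r)=\frac{25}{\sqrt r\,(5-\log r)^2}\quad(0<r\le1),\qquad W(r)=1\quad(r\ge1).
\]
Then $W$ is nonincreasing and $\sqrt r\,W(r)$ is nondecreasing. We abbreviate $W(d(x))$ to $W(x)$.

\begin{lemma}\label{timeint}
For a unit-speed trajectory $X$ and an interval $I$ with $0<|I|\le1$,
\[
\int_IW(X(\ell))\,d\ell\le\frac C{5-\log|I|}.
\]
\end{lemma}
\begin{proof}
There are boundedly many straight pieces, and boundedly many obstacles within distance $1$ of them. Fix one piece and one obstacle $K$. Let $\ell_*$ minimize $\dist(X(\ell),K)$ on the piece, and let $y\in K$ be nearest to $X(\ell_*)$. By minimality $(X(\ell)-X(\ell_*))\cdot n(y)\ge0$, so the outer ball at $y$ gives
\begin{equation}\label{quad}
\dist(X(\ell),K)\ge\sqrt{R_0^2+|\ell-\ell_*|^2}-R_0\ge c|\ell-\ell_*|^2 .
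\end{equation}
The integral is therefore at most $C\int_0^{|I|}W(\ell^2)d\ell$.
\end{proof}

Put $\|(\delta x,\delta v)\|_v=|\delta x|+|\delta v|/\br v$. A \emph{chain} is a path $z_\sigma=(x_\sigma,v_\sigma)$ made of finitely many straight segments, lying in $\Om\times\R^3$ except possibly at their ends, and finitely many jumps $(y,u)\to(y,R_yu)$. For $\mathsf w\in\{1,W\}$, its $\mathsf w$-length is $\int\mathsf w(x_\sigma)\|\dot z_\sigma\|_{v_\sigma}d\sigma$. Jumps cost nothing. Let $\rho_{\mathsf w}(z,\bar z)$ be the infimum of the $\mathsf w$-lengths of chains from $z$ to $\bar z$. These are pseudometrics and $\rho_1\le\rho_W$.

Along a chain of $1$-length $r$ starting at $z$, we have $e^{-r}\br v\le\br{v_\sigma}\le e^r\br v$. If $O_\sigma$ is the product of the reflections made before $\sigma$, then $O_\sigma^{-1}v_\sigma$ is continuous in $\sigma$, so
\begin{equation}\label{unfold}
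|O_\sigma^{-1}v_\sigma-v|\le re^r\br v .
\end{equation}
We compare $\rho_1$ and $\rho_W$ with the explicit quantity
\[
\dd(z,\bar z)=\min\Big\{\|z-\bar z\|_v,\ \inf_{y\in\p\Om}\Big(|x-y|+|\bar x-y|+\frac{|R_yv-\bar v|}{\br v}\Big)\Big\}.
\]

\begin{lemma}\label{metric}
There is $c_1>0$ such that, if $\min\{\dd,\rho_1\}\le c_1$ at $(z,\bar z)$, then
\[
c\,\dd\le\rho_1\le C\dd,\qquad \rho_W\le C\dd\,W(d(x)+\dd).
\]
The last expression is nondecreasing in $\dd$.
\end{lemma}
\begin{proof}
Take a chain of small $1$-length $r$ with jumps at $y_1,\dots,y_m$. These points lie on one obstacle, and $|R_{y_{j+1}}R_{y_j}-I|\le C|y_{j+1}-y_j|$. Pairing consecutive reflections shows that their product is within $Cr$ of $I$ or of $R_{y_1}$. By \eqref{unfold}, $\dd\le Cr$.

Conversely, suppose that $r=\|z-\bar z\|_v$ is small. If $d(x)\ge2r$, use the straight segment. Otherwise let $n=\nabla d(x)$ and go through $(x+5rn,v)$ and $(\bar x+5rn,\bar v)$. By convexity $d(x+sn)\ge s$ and $d(\bar x+sn)\ge s/2$ for $0\le s\le5r$, and $d\ge r$ on the middle segment. This chain has $1$-length at most $Cr$, and $W$-length at most $C\int_0^{r}W+CrW(r)\le CrW(r)$.

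If the second alternative defines $\dd$, apply this construction to the pairs $z,(y,v)$ and $(y,R_yv),\bar z$. Monotonicity in $\dd$ follows from that of $\sqrt r\,W(r)$.
\end{proof}

We shall use that $\Phi_\tau\bar z\to\Phi_\tau z$ in $\rho_1$ and $\rho_W$ as $\bar z\to z$. This follows from Lemma \ref{metric} and Lemma \ref{many} below, whose proof relies only on the present section.

\section{Grazing Singularity}

For $x\in\Om$ and $\omega\in\Sp$, consider the unit-speed trajectory from $(x,\omega)$. Suppose that it has no tangency. Let $y_1,\dots,y_N$ be its collisions within length $L$, so that $N\le1+L/d_0$. Put $y_0=x$ and $\ell_j=|y_j-y_{j-1}|$, and let $\chi_j\in(0,1]$ be the cosine of the angle of incidence at $y_j$. Define
\[
\Pi_L(x,\omega)=\prod_{j=1}^N\frac1{\chi_j}.
\]
If the trajectory has a tangency, set $\Pi_L=0$. Such directions are omitted from all integrals in this section.

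\subsection{From differences to the grazing product}

\begin{lemma}\label{segment}
Fix $\tau\in[0,T]$, $\mathsf w\in\{1,W\}$ and a straight segment in $\R^6$. For almost every translate $(z_\sigma)_{0\le\sigma\le1}$ of it that lies in $\Om\times\R^3$,
\[
\rho_{\mathsf w}(\Phi_\tau z_0,\Phi_\tau z_1)\le C\int_0^1e^{C|v_\sigma|\tau}\,\Pi_{|v_\sigma|\tau}(x_\sigma,\hat v_\sigma)\,\mathsf w(X_\sigma(\tau))\,\|\dot z_\sigma\|_{v_\sigma}\,d\sigma,
\]
where $X_\sigma(\tau)$ is the position of $\Phi_\tau z_\sigma$.
\end{lemma}
\begin{proof}
Consider a variation $(\delta X,\delta V)$ at a transversal collision with cosine $\chi$. The collision point moves by $\delta y=P\delta X^-$, where $P$ is the projection onto the tangent plane along $V^-$, and $|P|=1/\chi$. Differentiating the reflection law gives
\begin{equation}\label{var}
\delta X^+=R\,\delta X^-,\qquad \delta V^+=R\,\delta V^--2(V^-\cdot\delta n)n-2(V^-\cdot n)\delta n,
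\end{equation}
where $\delta n=S\delta y$ and $S$ is the shape operator. So a collision multiplies $\|\cdot\|_v$ by at most $C/\chi$. A flight of duration $s$ multiplies it by at most $e^{\br vs}$. The derivative of $\Phi_\tau$ therefore has norm at most $Ce^{C|v|\tau}\Pi_{|v|\tau}$.

Call $z$ exceptional if $v=0$, if its trajectory has a tangency, or if it is on $\p\Om$ at time $\tau$. The grazing set $\{(y,u):u\cdot n(y)=0,\ u\ne0\}$ is a $C^1$ manifold of dimension four. Flowing back from the first tangency, or from time $\tau$, covers the exceptional set by countably many $C^1$ images of open subsets of $\R^5$. Apply the area formula to their projections along the direction of the segment. It shows that almost every line in this direction meets the exceptional set in a countable set.

On such a line, $f(\sigma)=\rho_{\mathsf w}(\Phi_\tau z_0,\Phi_\tau z_\sigma)$ is continuous. It is locally Lipschitz on an open set with countable complement, and $|f'|$ is bounded almost everywhere by the stated integrand. Hence $f(1)\le|f([0,1])|\le\int_0^1|f'|$.
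\end{proof}

\subsection{Averaging the grazing product}

Fix $x\in\Om$ and $L\ge1$. An \emph{itinerary} $\iota=(K^1,\dots,K^j)$ is the list of obstacles hit in the first $j$ collisions. Let $U_\iota$ be the open set of directions whose first $j$ contacts are transversal collisions with itinerary $\iota$.

\begin{lemma}[Almost tangent rays]\label{area}
The map $\omega\mapsto y_j$ is injective on $U_\iota$. For $0<h\le1$, the image of $U_\iota\cap\{\chi_j<h\}$ has area at most $Ch$, with $C$ independent of $x$, $j$ and $\iota$.
\end{lemma}
\begin{proof}
Define
\[
\psi(y)=\min_{p_i\in K^i}\big(|x-p_1|+|p_1-p_2|+\dots+|p_{j-1}-y|\big),
\]
with $\psi(y)=|y-x|$ if $j=1$. A partial minimum of a convex function is convex, so $\psi$ is convex. For $j\ge2$ it is also a minimum of functions ${\rm const}+|y-p|$ with $p\in K^{j-1}$, so it is semiconcave near $K^j$ with constant $C/d_0$. Thus $\nabla\psi$ is uniformly Lipschitz near $K^j$. It equals the unit vector from $p_{j-1}$ to $y$ for any minimizer.

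Along a billiard trajectory, the gradient of the length with respect to $p_i$ is $-2\chi_in(y_i)$. Its product with $p_i-y_i$ is nonnegative for $p_i\in K^i$. By convexity, $(y_1,\dots,y_{j-1})$ is a minimizer for $y=y_j$. Hence the trajectory arrives at $y_j$ in the direction $\nabla\psi(y_j)$, after length $\psi(y_j)$. Reversing it proves injectivity.

On $\Sigma=\p K^j$, write $u=\nabla\psi=\xi+gn$ with $\xi$ tangent. Then $|u|=1$ and $g(y_j)=-\chi_j$. Almost everywhere on $\Sigma$,
\[
0=u\cdot\p_\xi u=\xi\cdot\p_\xi u+g\,n\cdot\p_\xi u,\qquad \xi\cdot\p_\xi u\ge0,
\]
the second by monotonicity of $\nabla\psi$. Where $g<0$ it follows that $n\cdot\p_\xi u\ge0$, and so
\[
\p_\xi g=n\cdot\p_\xi u+\xi\cdot S\xi\ge(1-g^2)/R_0 .
\]
We may assume $h\le\frac12$. With $g_h=\max\{-h,\min\{g,0\}\}$,
\[
\frac3{4R_0}\big|\{-h<g<0\}\big|\le\int_\Sigma\p_\xi g_h=-\int_\Sigma g_h\operatorname{div}_\Sigma\xi\le h\int_\Sigma|\operatorname{div}_\Sigma\xi| .
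\]
For $j\ge2$ the divergence is bounded. For $j=1$ it is at most $C(1+|y-x|^{-1})$. Convexity gives $|\Sigma\cap B(x,r)|\le4\pi r^2$, whence
\begin{equation}\label{ahl}
\int_{\Sigma'}\frac{dA(y)}{|y-x|}\le C|\Sigma'|^{1/2}\qquad(\Sigma'\subset\Sigma).
\end{equation}
This covers the case $j=1$.
\end{proof}

Put $m_1=1+\ell_1/\chi_1$ if $N\ge1$, $m_j=1/\chi_j$ for $2\le j\le N$, and $m_j=1$ for $j>N$. Define measures on $\Sp$ by $d\mu_j=m_1\cdots m_j\,d\omega$, and let $\mu=\mu_{\bar N}$ with $\bar N=1+\lfloor L/d_0\rfloor$.

\begin{proposition}[Non-concentration]\label{nonconc}
For every Borel set $E\subset\Sp$,
\[
\mu(E)\le e^{CL}|E|^{\kappa},\qquad \kappa=3^{-\bar N}\ge e^{-CL}.
\]
\end{proposition}
\begin{proof}
\textbf{Step 1} (Jacobians). Let $\mathcal J_j$ be the Jacobian of $\omega\mapsto y_j$, so that $\mathcal J_1=\ell_1^2/\chi_1$. Let $H_j^\mp$ be the curvature operators of the front from $x$ just before and after the $j$-th collision. They act on the planes orthogonal to the ray, which we identify by the reflection. Formula \eqref{var} and free flight give the mirror equations
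\begin{gather*}
H_1^-=\ell_1^{-1}I,\qquad H_j^+=H_j^-+\Theta_j,\qquad H_{j+1}^-=H_j^+(I+\ell_{j+1}H_j^+)^{-1},\\
\chi_{j+1}\mathcal J_{j+1}=\det(I+\ell_{j+1}H_j^+)\,\chi_j\mathcal J_j,\qquad \Theta_j=2\chi_jP^{\mathsf T}SP .
\end{gather*}
All these operators are symmetric and nonnegative. A unit vector in the plane of incidence is stretched by $P$ to length $1/\chi_j$, so $\operatorname{tr}\Theta_j\ge2/(R_0\chi_j)$. Since $\ell_{j+1}\ge d_0$, we obtain $\chi_{j+1}\mathcal J_{j+1}\ge c\mathcal J_j$. At the first step we use instead
\[
\chi_2\mathcal J_2=\ell_1^2\det\big(I+\ell_2(\ell_1^{-1}I+\Theta_1)\big)\ge\ell_2^2\det(I+\ell_1\Theta_1)\ge cm_1 .
\]
Consequently $m_1\cdots m_j\le C^j\mathcal J_j$ for $2\le j\le N$.

\textbf{Step 2} (Itineraries). For large $\lambda$ we have $\sum_{l\ne i}e^{-\lambda\dist(K_i,K_l)}\le\frac12$ for every $i$. So at most $2e^{\lambda L}$ itineraries with a given first obstacle occur within length $L$. There are at most $CL^3$ first obstacles. The total number is at most $e^{CL}$.

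\textbf{Step 3} (Iteration). Let $0<h\le1$, and let $A=e^{CL}\ge8\pi L$ with $C$ large. For $j\ge2$, Steps 1 and 2 and Lemma \ref{area} give $\mu_j(N\ge j,\ \chi_j<h)\le Ah$. Hence
\[
\mu_j(E)\le h^{-1}\mu_{j-1}(E)+Ah .
\]
For $j=1$ we have $(\ell_1/\chi_1)d\omega=dA(y_1)/|y_1-x|$. By Lemma \ref{area} and \eqref{ahl},
\[
\mu_1(E)\le2Lh^{-1}|E|+Ah^{1/2}.
\]
Put $q_0=2L|E|/A\le1$ and $q_j=\mu_j(E)/A$. Then $q_j\le q_{j-1}/h+h^{1/2}$ for all $j\ge1$. The choice $h=\min\{1,q_{j-1}^{2/3}\}$ gives $q_j\le2\max\{q_{j-1},q_{j-1}^{1/3}\}$. By induction $q_j\le2^jq_0^{3^{-j}}$, and we take $j=\bar N$.
\end{proof}

\begin{proposition}\label{average}
For $x\in\Om$, $v\in\R^3$ and $L\ge1$,
\[
\int_{\R^3}\kk_c(v,u-v)\,\Pi_L(x,\hat u)\,\frac{du}{|u|}\le e^{CL}W(x).
\]
\end{proposition}
\begin{proof}
By Fatou's lemma we may assume $v\ne0$. Put $\Lambda(\omega)=\log(4/|\omega-\hat v|)$. We have $\Pi_Ld\omega=\varphi\,d\mu$, where $\varphi=1/(\chi_1+\ell_1)$ if $N\ge1$ and $\varphi=1$ otherwise. By Lemma \ref{radial} it suffices to bound $\int\varphi\Lambda\,d\mu$.

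Proposition \ref{nonconc} gives $\mu(\Lambda>s)\le e^{CL}e^{-2\kappa s}$. As $\kappa^{-1}\le e^{CL}$, we get $\int(\Lambda+\Lambda^2)d\mu\le e^{CL}$. If $d=d(x)$ is bounded below, then $\varphi\le C$ and we are done.

Let $d$ be small. By \eqref{dist}, $d\le C(\chi_1+\ell_1)^2$, so $\varphi\le Cd^{-1/2}$. If $\chi_1+\ell_1<d^{1/4}$, then $y_1$ lies on the obstacle nearest to $x$ and
\[
|\omega\cdot\nabla d(x)|\le\chi_1+C\ell_1\le Cd^{1/4}.
\]
Thus $E=\{\varphi>d^{-1/4}\}$ has $|E|\le Cd^{1/4}$. By the Cauchy--Schwarz inequality on $E$,
\[
\int\varphi\Lambda\,d\mu\le e^{CL}\big(d^{-1/4}+d^{-1/2}d^{\kappa/8}\big).
\]
Since $d^{\kappa/8}\le C\kappa^{-2}(5-\log d)^{-2}$, this is at most $e^{CL}W(d)$.
\end{proof}

\section{Seminorm estimates}

\subsection{Difference estimates}

\begin{lemma}\label{contract}
Consider a chain from $z$ to $\bar z$ of $W$-length $\mathcal L\le1/(2\br v)$. Let $O$ be the product of its reflections, and use the notation \eqref{transl}. For large $\beta$, for $b>0$ and for $0\le t\le T$,
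\begin{align}
\int\kk_c(v,\zeta)\int_0^Te^{-\beta(1+|v+\zeta|)\tau}\rho_W(\Phi_\tau z_\zeta,\Phi_\tau\bar z_\zeta)\,d\tau\,d\zeta&\le\frac C{\log\beta}\,\mathcal L,\label{c1}\\
\int\kk_c(v,\zeta)\,e^{-b|v+\zeta|^2}\rho_1(\Phi_tz_\zeta,\Phi_t\bar z_\zeta)\,d\zeta&\le C_b\,\mathcal L,\label{c2}
\end{align}
where $C$ does not depend on $\beta$.
\end{lemma}
\begin{proof}
The path $(x_\sigma,u)$ with $u=v_\sigma+O_\sigma\zeta$ is a chain from $z_\zeta$ to $\bar z_\zeta$. By the triangle inequality it suffices to treat each of its segments. By \eqref{unfold}, $|O_\sigma^{-1}v_\sigma-v|\le1$. Therefore
\begin{gather*}
\big||u|-|v+\zeta|\big|\le1,\qquad \|\dot z_\sigma\|_u\le2\br\zeta\|\dot z_\sigma\|_{v_\sigma},\\
\br\zeta\kk_c(v,\zeta)\le C\kk_{c/2}(v_\sigma,u-v_\sigma).
\end{gather*}
Suppose first that Lemma \ref{segment} applies to the segment for almost every $(\zeta,\tau)$. Put $\ell=|u|\tau$ and split the range of $\ell$ into unit intervals. In the first interval, split again at $\ell=\beta^{-1/2}$. Lemma \ref{timeint} gives
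\[
\int_0^Te^{-(\beta-C)|u|\tau}\Pi_{|u|\tau}W(X(\tau))\,d\tau\le\frac C{|u|}\Big(\frac{\Pi_1}{\log\beta}+\sum_{m\ge1}e^{-(\beta-C)m}\Pi_{m+1}\Big),
\]
where $\Pi$ and $X$ refer to the trajectory from $(x_\sigma,u)$. Multiply by $\kk_{c/2}(v_\sigma,u-v_\sigma)$ and integrate in $u$. By Proposition \ref{average} the result is at most $CW(x_\sigma)/\log\beta$. Integration against $\|\dot z_\sigma\|_{v_\sigma}d\sigma$ gives \eqref{c1}.

For \eqref{c2}, take $m=\lfloor|u|T\rfloor$ and observe that, for any fixed $\beta$,
\[
e^{-b|v+\zeta|^2}e^{C|u|t}\Pi_{|u|t}\le\frac{C_{b,\beta}}{|u|}e^{-\beta m}\Pi_{m+1}.
\]
Sum over $m$ and use Proposition \ref{average} again.

In general, take a compact subsegment in $\Om\times\R^3$ and translate it in $x$ by a small vector. For almost every such vector, Lemma \ref{segment} applies for almost every $(\zeta,\tau)$, and also for almost every $\zeta$ at $\tau=t$. Let the vector tend to zero, and then exhaust the segment. Continuity of the flow and Fatou's lemma finish the proof.
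\end{proof}

\subsection{Uniform estimate of the collision terms}

We first rewrite the assumption on $F_0$. For any $a_3<a$ and all $z,\bar z$,
\begin{equation}\label{data}
|F_0(z)-F_0(\bar z)|\le CM\big(e^{-a_3|v|^2}+e^{-a_3|\bar v|^2}\big)\rho_1(z,\bar z)^\theta .
\end{equation}
To see this, assume $|v|\le|\bar v|$. If $\rho_1\ge c/\br v$, use the upper bound on $F_0$. Otherwise use Lemma \ref{metric}, the condition \eqref{spec}, and at most two applications of the H\"older bound in \eqref{hyp}.

\begin{proposition}[Seminorm estimate]\label{semi}
For every $0<a_1<a$, all $t\in[0,T]$ and all $z,\bar z$,
\[
\E(t;z,\bar z)\le CM^2\big(e^{-a_1|v|^2}+e^{-a_1|\bar v|^2}\big)\rho_W(z,\bar z)^\theta .
\]
The constant depends on $M$ only through an upper bound for $M$.
\end{proposition}
\begin{proof}
Choose $a_1<a_2<a_3<a$ and $\lambda=(a_2-a_1)/T$. Given a large $\beta$, choose $\Lambda_0\geq0$ with $\Lambda_0+\lambda r^2\ge\beta(2+r)$ for all $r\ge0$. Set
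\[
w_t(v)=e^{\Lambda_0t-(a_2-\lambda t)|v|^2}.
\]
For $\eta>0$ let $\phi_\eta(r)=\eta^{\theta-1}(\eta+r)$. This function is affine and $\phi_\eta(r)\ge r^\theta$. Define
\[
\mathfrak H_\eta=\sup_{t,z,\bar z}\frac{\E(t;z,\bar z)}{(w_t(v)+w_t(\bar v))\,\phi_\eta(\rho_W(z,\bar z))}.
\]
By \eqref{Qbd} and $\phi_\eta\ge\eta^\theta$, this is finite without any prior regularity of $F$.

Assume by symmetry that $|v|\le|\bar v|$. If $\rho_W(z,\bar z)\ge1/(4\br v)$, then \eqref{Qbd} bounds the quotient by $CM^2$. Otherwise choose a chain of $W$-length $\mathcal L\le\min\{\rho_W+\eta,1/(2\br v)\}$, with reflection product $O$. By \eqref{unfold}, Lemma \ref{nonlin} applies with the weight $w_t$, since the factor $e^{\Lambda_0t}$ cancels.

Let $u=v+\zeta$ and $\bar u=\bar v+O\zeta$, so that $||u|-|\bar u||\le1$. At both $u$ and $\bar u$ we have $w_{t-\tau}/w_t\le e^{-\beta(1+|u|)\tau}$. Speeds are conserved by the flow. So \eqref{diff} and \eqref{data} give, with $b=(a_3-a_2)/2$,
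\begin{align*}
\frac{|F(t,z_\zeta)-F(t,\bar z_\zeta)|}{w_t(u)+w_t(\bar u)}
&\le CMe^{-b|u|^2}\phi_\eta\big(\rho_1(\Phi_{-t}z_\zeta,\Phi_{-t}\bar z_\zeta)\big)\\
&\quad+\mathfrak H_\eta\int_0^te^{-\beta(1+|u|)\tau}\phi_\eta\big(\rho_W(\Phi_{-\tau}z_\zeta,\Phi_{-\tau}\bar z_\zeta)\big)d\tau .
\end{align*}
Integrate against $CM\kk_c(v,\zeta)d\zeta$. Since $\phi_\eta$ is affine, Lemma \ref{contract} applies, and $\phi_\eta(\mathcal L)\le2\phi_\eta(\rho_W)$. Taking the supremum,
\[
\mathfrak H_\eta\le CM^2+\frac{CM}{\log\beta}\,\mathfrak H_\eta,
\]
with $C$ independent of $\beta$ and $\eta$. Fix $\beta$ so large that the last coefficient is at most $\frac12$. Then $\mathfrak H_\eta\le CM^2$ for all $\eta>0$. Finally $\inf_\eta\phi_\eta(r)\le2r^\theta$ and $w_t(v)\le e^{\Lambda_0T}e^{-a_1|v|^2}$.
\end{proof}

\section{Regularity estimate}\label{sec:reg}

\subsection{H\"older estimates of trajectories}

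The square-root estimate for one obstacle appears in \cite{KL}. We need a version that covers the times between the two bounces and records the factor $|v|$ at low speed.

\begin{lemma}[One obstacle]\label{one}
Suppose that there is a single obstacle $K$. Let $\tau>0$, and suppose that $r=(1+\br v\tau)\|z-\bar z\|_v$ is small. For $0\le s\le\tau$,
\[
\dd(\Phi_sz,\Phi_s\bar z)\le C(1+\br v\tau)\Big(r+\frac{|v|}{\br v}\sqrt r\Big).
\]
If the trajectory of $z$ has no grazing encounter in $[0,\tau]$ and $r\le c\e^2$, the bound improves to $C(1+\br v\tau)r/\e$.
\end{lemma}
\begin{proof}
Let $p(s)=x+sv$. The trajectory is $X(s)=p(s)+(s-s_1)_+J$, where $s_1\ge0$ is the time of the transversal collision, $y=p(s_1)$, $b=-v\cdot n(y)>0$ and $J=2bn(y)$. If there is no such collision, put $s_1=\infty$ and $J=0$. Use bars for $\bar z$. We have $|p-\bar p|\le r$ on $[0,\tau]$ and $|v-\bar v|\le r\br v$.

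The stated bounds change only by constants if the two points are exchanged. So we may assume $s_1\le\bar s_1$. We may also assume $s_1\le s$, since otherwise both motions are free up to time $s$.

\textbf{Case 1:} $\bar s_1=\infty$. For $\sigma=R_1b/|v|^2$, the point $y+\sigma v$ lies at depth at least $R_1b^2/(2|v|^2)$ in the inner ball at $y$. It is within $r+\sigma|v-\bar v|$ of $\bar p(s_1+\sigma)$, which is not interior to $K$. Therefore
\begin{equation}\label{case1}
b\le C(|v-\bar v|+|v|\sqrt r).
\end{equation}
This gives the first bound.

\textbf{Case 2:} $\sigma=\bar s_1-s_1<\infty$. Since $\dist(\bar p(s_1),K)\le r$, inequality \eqref{dist} at $\bar y$ gives $\sigma\bar b+\sigma^2|\bar v|^2\le Cr$. Put $D=r+\sigma|\bar v|\le C\sqrt r$. Then $|y-\bar y|\le D$, and
\[
|J-\bar J|\le C(|v-\bar v|+|v|D),\qquad |X(s)-\bar X(s)|\le r+\tau|J-\bar J|+2\sigma\bar b .
\]
For $s\ge\bar s_1$ the velocities differ by at most $|v-\bar v|+|J-\bar J|$.

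For $s_1\le s<\bar s_1$, let $y_*\in K$ be nearest to $\bar X(s)$. Then $|\bar X(s)-y_*|\le r$, since the barred particle is still approaching $K$, and $|y_*-y|\le2D$. Hence $|R_{y_*}R_yv-\bar v|\le|v-\bar v|+C|v|D$, and we use the second alternative in $\dd$. In both ranges,
\[
\dd(\Phi_sz,\Phi_s\bar z)\le C(1+\br v\tau)\big(r+|v|D/\br v\big).
\]
This proves the first bound.

Now assume that one of the two trajectories has no grazing encounter and that $r\le c\e^2$. At time $s_1$ it is within $r$ of $y$, so $b\ge c'\e\br v$. For small $c$, \eqref{case1} excludes Case 1. In Case 2 we get $\bar b\ge b-\frac12|J-\bar J|\ge b/2$, and so $D\le Cr/\e$.
\end{proof}

\begin{lemma}[Many obstacles]\label{many}
Let $t\le T$ and $k=k_\e(t,z)$. There is $C=C(\e,T)$ such that, if $r=e^{C\br v}|z-\bar z|^{2^{-k}}\le1$, then
\[
\sup_{0\le\tau\le t}\dd(\Phi_{-\tau}z,\Phi_{-\tau}\bar z)\le c_1r .
\]
\end{lemma}
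\begin{proof}
Cut $[0,t]$ into $m\le1+3|v|T/d_0$ intervals, of lengths $\tau_i$, each containing at most one encounter. Choose the cutting times so that $d(X)>\e$ there. Put $A_i=C_\e(1+\br v\tau_i)^2$ and $r_0=\|z-\bar z\|_v$. Let $r_i=A_i\sqrt{r_{i-1}}$ if the $i$-th interval contains a grazing encounter, and $r_i=A_ir_{i-1}$ otherwise. Then
\[
r_m\le r_0^{2^{-k}}\prod_iA_i\le r_0^{2^{-k}}C_\e^me^{2\br vT}.
\]
For large $C$ this gives $r_m\le c_1r$ and $r_m\le c\e^2$.

Apply Lemma \ref{one} inductively, with only the obstacle of the $i$-th encounter present. On that interval the two positions stay less than $\e$ apart. So the second particle meets no other obstacle, and its motion is the true one. At a cutting time $d(X)>\e>r_i$, so $\dd$ is given by its first alternative. The induction continues and gives $\dd\le r_i$ on the $i$-th interval.
\end{proof}

\subsection{H\"older regularity: Proof of the Main Theorem}

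\begin{proof}[Proof of Theorem \ref{main}]
Fix $a'<a''<a$ and let $r$ be as in Lemma \ref{many}. Since $e^{C\br v}e^{-a''|v|^2}\le Ce^{-a'|v|^2}$, it suffices to bound the difference by $Ce^{-a''|v|^2}r^\theta$. If $r>1$, this follows from \eqref{hyp}.

Let $r\le1$ and $\delta=\sup_{\tau\le t}\dd(\Phi_{-\tau}z,\Phi_{-\tau}\bar z)\le c_1r$. Combine \eqref{diff}, \eqref{data}, Proposition \ref{semi}, Lemma \ref{metric} and H\"older's inequality, with Gaussian exponents in $(a'',a)$. We obtain
\[
|F(t,z)-F(t,\bar z)|\le Ce^{-a''|v|^2}(\delta^\theta+I^\theta),\qquad I=\delta\int_0^tW\big(d(X(\tau))+\delta\big)d\tau .
\]
By Lemma \ref{timeint} and the bound $W(\delta)\le\delta^{-1/2}$,
\begin{equation}\label{I}
I\le C\min\big\{\delta(1+|v|^{-1}),\ \sqrt\delta\big\}.
\end{equation}
If $|v|\ge v_0:=\min\{\e,d_0/(4T)\}$, then $I\le C\delta$ and we are done.

If $|v|<v_0$, there is at most one encounter, and it is necessarily grazing. If there is none, then $d(X)>\e$ throughout and again $I\le C\delta$. If there is one, then $k=1$. With $r_0=|z-\bar z|$, Lemma \ref{one} gives $\delta\le C(r_0+|v|\sqrt{r_0})$. Use the first bound in \eqref{I} when $|v|\ge\sqrt{r_0}$ and the second otherwise. In both cases $I\le C\sqrt{r_0}\le Cr$.
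\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) and the first claim of (iii) follow by counting encounters. For the second claim, continuity of the flow shows that $k_\e=0$ near the point when $\e$ is small.

For (ii) we show that, if $\e$ is small depending on $\Om$ and $T$, only the first and last encounters can be grazing. Suppose that a grazing encounter with $K_i$ is preceded by an encounter with $K_j$ and followed by one with $K_l$. Then $i\notin\{j,l\}$ and $|v|\ge d_0/(3T)$.

By \eqref{quad}, the path has length $O(\sqrt\e)$ during the encounter, so $\nabla d$ varies by $O(\sqrt\e)$ along it. The collision with $K_i$, if there is one, therefore deflects the path by an angle $O(\sqrt\e)$. Hence $K_i$ is within $O(\sqrt\e)$ of a segment from $K_j$ to $K_l$. For small $\e$ this contradicts the no-eclipse condition.
\end{proof}

\section{Optimality}

\subsection{Repeated square roots}

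\begin{proof}[Proof of Theorem \ref{sharp}]
In the first three steps we parametrize backward trajectories by arclength. We then choose the speed so that the whole path takes time $t$.

\textbf{Step 1} (One tangency). Let a ray run along the $x_1$-axis and touch $K$ at $y$, with $n=n(y)=\pm e_3$. Let a second ray be $O(\delta)$-close to it in position and direction. Suppose that, when it passes $y$, it is displaced along $-n$ by an amount comparable to $\delta$.

By the inner ball at $y$, its straight continuation reaches depth $c\delta$ in $K$. So it collides at some $\bar y$, with cosine $\chi$. As $\bar y$ is within $O(\delta)$ of the tangent plane at $y$, the outer ball gives $|\bar y-y|\le C\sqrt\delta$. Hence $\chi\le C\sqrt\delta$. By the outer ball at $\bar y$, the depth reached is at most $R_0\chi^2$. Hence $\chi\ge c\sqrt\delta$.

The direction changes by $2\chi n+O(\delta)$. After a further fixed length $\ell$, the displacement is $2\chi\ell n+O(\delta)$, with $\chi\approx\sqrt\delta$.

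\textbf{Step 2} (The segment in (i)). Let the backward trajectory of $z$ traverse the segment. Obtain $z_\delta$ by shifting the position by $-\delta n(y_1)$. Since the normals alternate, Step 1 applies $k$ times, with $\delta,\delta^{1/2},\dots$ in turn. Together with Lemma \ref{one} it gives, for $\delta'=\delta^{2^{-k}}$,
\begin{equation}\label{lower}
\sup_{\tau\le t}\dd(\Phi_{-\tau}z,\Phi_{-\tau}z_\delta)\le C\delta',\qquad |(X_\delta(t)-X(t))\cdot e_3|\ge c\delta',
\end{equation}
where $X$ and $X_\delta$ are the two backward positions.

For one obstacle, any short tangent segment has $k=1$. For two obstacles, the function $e\mapsto\min_{K_2}x\cdot e-\max_{K_1}x\cdot e$ changes sign on $\Sp$. At a zero, one plane supports $K_1$ and $K_2$ from opposite sides. The segment joining the contact points, slightly extended, has $k=2$. Under the no-eclipse condition it meets no other obstacle.

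\textbf{Step 3} (Four balls). The $x_1$-axis carries a periodic orbit between the two end balls, tangent to the upper and lower balls. Start at $(-4,0,0)$, shift upward by $\delta$, and work in the plane $x_2=0$.

Call the perturbation \emph{upward of order} $\delta$ if its height is comparable to $\delta$, its vertical velocity lies in $[0,C\delta]$, and its horizontal displacement is $O(\delta)$. Define \emph{downward} symmetrically. An upward perturbation stays upward, of the same order, in free flight and when it passes the lower ball, which it misses. The same holds at an end ball, where the vertical velocity increases by twice the height, up to $O(\delta^2)$. At the upper ball, Step 1 turns it into a downward perturbation of order $\sqrt\delta$. The symmetric statements hold for downward perturbations.

Each passage between the end balls therefore takes at least one square root. After $m$ passages, ending at $(\pm4,0,0)$, we obtain \eqref{lower} with some $k\ge m$ independent of small $\delta$. Choose $m$ with $2^{-m}<\beta$, and take $\theta=1$ below.

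\textbf{Step 4} (The nonlinear equation). Let $z_0=(x_0,v_0)=\Phi_{-t}z$. Take $\phi\in C_c^\infty(\Om\times\R^3)$ with $0\le\phi\le1$, equal to $1$ near $z_0$ and supported in $|x-x_0|<1$. Put
\[
F_0=\epsilon\,\phi\,\big(1+\operatorname{sgn}(s)|s|^\theta\big),\qquad s=(x-x_0)\cdot e_3 .
\]
For small $\epsilon$, Lemma \ref{exist} gives a solution on $[0,t]$ satisfying \eqref{hyp} with $a=1$ and $M\le C\epsilon$.

Apply \eqref{diff} to $z$ and $z_\delta$. By \eqref{lower}, $|\Delta(0)|\ge c\epsilon(\delta')^\theta$, and by \eqref{Qbd}, $\tilde\nu\le C\epsilon$. By Proposition \ref{semi} and Lemmas \ref{timeint} and \ref{metric}, the right side of \eqref{diff} is at most $C\epsilon^2(\delta')^\theta$. The constants do not depend on $\epsilon$ or $\delta$. Hence
\[
|F(t,z_\delta)-F(t,z)|\ge(c\epsilon-C\epsilon^2)\,\delta^{\theta2^{-k}} .
\]
Fixing $\epsilon$ small proves both parts.
\end{proof}

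\subsection{A discontinuous solution}

The construction adapts Taylor's example of rays that branch at a point of infinite-order contact \cite{Ta}; see also \cite[\S24.3]{Ho}.

\begin{proof}[Proof of Theorem \ref{disc}]
\textbf{Step 1} (The wall). Put $s_j=2^{-j}$ and $g_j=2^{-j^2}$ for $j\ge3$. Let $P_0$ and $P_1$ be the piecewise linear functions through the points $(s_j,g_j)$ with $j$ even and $j$ odd, respectively. Both are positive, increasing and convex on $(0,s_4]$, and their slopes tend to zero at $0$.

For $j\ge5$, let $l_j$ be the affine function through $(s_j,g_j)$ whose angle of inclination is the mean of those of the two adjacent edges of its polygon. It lies strictly below that polygon except at $s_j$, and its slope is at most $2^jg_{j-2}$. On $|s-s_j|\le2^{-4j}$,
\[
|l_j|\le g_j+2^{-3j}g_{j-2}=(2^{1-2j}+2^{-j-3})g_{j-1}<g_{j-1}/6,
\]
whereas the other polygon is at least $g_{j-1}/6$ there.

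Take $\phi\in C_c^\infty(-1,1)$ with $0\le\phi\le1$ and $\phi=1$ near $0$. Define
\[
h(s)=\sum_{j\ge5}\phi\big(2^{4j}(s-s_j)\big)\,l_j(s)\qquad(s>0).
\]
The supports are disjoint. The $j$-th term has $C^m$ norm $O(2^{4jm}g_{j-1})$, which tends to zero. So $h$ is smooth and vanishes to infinite order at $0$. Extend it smoothly to $s\le0$, strictly concave for $s<0$ and with $h(-2)>-1$. Then $h<0$ for $s<0$.

Choose a bounded smooth obstacle that coincides with $\{x_3<h(x_1)\}$ in $(-2,2)^3$. The graphs of $P_0$ and $P_1$, placed in the plane $x_2=0$, lie above the wall except at their vertices, where the reflection law holds. They are two billiard trajectories with transversal reflections accumulating at the origin.

\textbf{Step 2} (The two trajectories merge). Choose a small $\ell_*$ such that the points of the two polygons at arclength $\ell_*$ from the origin are distinct and are not vertices. Let $z_0,z_1$ be these points, with unit velocities along the polygons toward the origin. Put $t=\ell_*+1$ and $z_*=(-e_1,-e_1)\in\Om\times\R^3$. We claim that for each neighborhood $U$ of $z_*$, the map $\Phi_t$ sends almost every point of some neighborhood of $z_i$ into $U$, for $i=0,1$.

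Fix a large $j$. Points close enough to $z_i$ follow $P_i$ through finitely many transversal reflections until $0<x_1<s_j$. Their height and inclination $\vartheta$ are then $o(1)$ as $j\to\infty$. The component $v_2$ is conserved and small, so it suffices to follow the motion in the $(x_1,x_3)$-plane.

The quantity $|\vartheta-\arctan h'(x_1)|$ is unchanged by a reflection. In free flight it changes by at most the variation of $\arctan h'$, which is $o(1)$ on $[0,s_j]$. Almost every trajectory has finitely many reflections. Such a trajectory therefore keeps moving left, and reaches $x_1=0$ at time $\ell_*+o(1)$ with height and inclination $o(1)$.

By concavity of $h$ on $s\le0$, it then has at most one more reflection before time $t$. This occurs where $|h|=o(1)$, hence where $h'=o(1)$. The claim follows.

\textbf{Step 3} (The solution). Let $\phi_0\in C_c^\infty(\Om\times\R^3)$ be nonnegative, equal to $1$ near $z_0$ and to $0$ near $z_1$. For $F_0=\epsilon\phi_0$ with $\epsilon$ small, Lemma \ref{exist} gives
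\[
|F(t)-F_0\circ\Phi_{-t}|\le C\epsilon^2\le\epsilon/4\quad\text{a.e.}
\]
The flow preserves measure. So every neighborhood of $z_*$ contains a set of positive measure on which $F(t)\ge3\epsilon/4$, and another on which $F(t)\le\epsilon/4$. Rescaling the speed gives the result for any prescribed $t>0$.
\end{proof}

\end{document}
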